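# A short proof that Kochergin flows have countable Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fayad, Forni and Kanigowski proved that a special flow over a typical circle rotation, under a roof with one symmetric singularity of order $|x|^{-\gamma}$, has Lebesgue spectrum of infinite multiplicity when $0.999<\gamma<1$. We give a short, elementary proof. Instead of estimating correlations in $L^2$, we write the spectral density as a series and sum its dyadic blocks in $L^1$. One estimate, obtained by one integration by parts, gives both the spectral type and the multiplicity. The proof works for every $0<\gamma<1$ and needs no symmetry.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\|x\|$ be the distance from $x$ to $0$ in $\mathbb T$. Let $\alpha$ be irrational and let $\varphi>0$ be integrable on $\mathbb T$. The Birkhoff sums $\varphi_n$, $n\in\mathbb Z$, are defined by $\varphi_0=0$ and $\varphi_{n+1}(x)=\varphi_n(x)+\varphi(x+n\alpha)$. The *special flow* on $M=\{(x,s):0\le s<\varphi(x)\}$ is
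$$T^t(x,s)=(x+n\alpha,\ s+t-\varphi_n(x)),\qquad\text{where }\varphi_n(x)\le s+t<\varphi_{n+1}(x).$$
It preserves $dx\,ds$. Put $U_tf=f\circ T^t$, and let $L^2_0(M)$ be the space of functions of mean zero. The flow has *countable Lebesgue spectrum* if $(U_t)$ on $L^2_0(M)$ is unitarily equivalent to the direct sum of countably infinitely many copies of multiplication by $e^{it\tau}$ on $L^2(\mathbb R,d\tau)$.

### Previous results

Roofs with a singularity of order $\|x\|^{-\gamma}$ arise from area-preserving surface flows with a degenerate fixed point. Kochergin [Ko] proved mixing for such flows, and Fayad [Fa] obtained a polynomial rate for a class of them. The best previous spectral result is the following.

**Theorem (Fayad–Forni–Kanigowski [FFK, Theorem 2]).** *Let $0.999<\gamma<1$ and let $\varphi\in C^2(\mathbb T\setminus\{0\})$ be positive. Suppose that, as $x\to0$, the functions $\varphi$, $-\operatorname{sgn}(x)\varphi'$, $\varphi''$ are asymptotic to positive multiples of $|x|^{-\gamma}$, $|x|^{-1-\gamma}$, $|x|^{-2-\gamma}$. Suppose that $\|q\alpha\|\ge c/(q\log^{1+\xi}q)$ for all $q\ge2$, with $c>0$ and $0<\xi<1/10$. Then the special flow has countable Lebesgue spectrum.*

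They deduce that some real analytic conservative flow on $\mathbb T^2$ with exactly one fixed point has countable Lebesgue spectrum [FFK, Theorem 1].

I know of no other proof of their theorem. Their method is adapted to flows on $\mathbb T^5$ in [AFK]. Frączek, Kanigowski and Ulcigrai [FKU, §1.2] note that the method requires $\gamma>1/2$, and that for $\gamma<1/2$ the nature of the spectrum is unclear even conjecturally.

### Results

**Theorem A.** *Let $0<\gamma<1$. Let $\varphi\in C^2(\mathbb T\setminus\{0\})$ be positive, and suppose that for some $C>0$*
$$C^{-1}\|x\|^{-2-\gamma}\le\varphi''(x)\le C\|x\|^{-2-\gamma}\qquad\text{for all }x\ne0\text{ near }0.\tag{S}$$
*Let $\alpha$ be of Roth type: for every $\varepsilon>0$ there is $c_\varepsilon>0$ such that*
$$\|q\alpha\|\ge c_\varepsilon\, q^{-1-\varepsilon}\qquad\text{for all }q\ge1.\tag{D}$$
*Then the special flow has countable Lebesgue spectrum.*

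The hypotheses of [FFK] imply (S) and (D), so Theorem A contains their theorem. The larger range of exponents also gives an explicit version of their analytic example.

**Corollary B.** *Let $\alpha\in(0,1)$ be of Roth type, for instance $\alpha=\sqrt2-1$. The flow*
$$\dot x=(1-\alpha)(1-\cos2\pi y),\qquad\dot y=\alpha(1-\cos2\pi x)$$
*on $\mathbb T^2$ preserves area, has exactly one fixed point, and has countable Lebesgue spectrum.*

### What is new in the proof

The proof in [FFK] shows that correlations are square integrable in time. The set where the shear $\varphi_n'$ is weak is too large to discard in such an estimate. It is therefore organised into towers, whose images are shown to equidistribute, and treated by a bootstrap argument. The estimates are then reworked on long flow boxes to obtain the multiplicity.

We estimate the spectral density in $L^1$. In this norm an exceptional set of measure $N^{-c}$ can be discarded, however small $c>0$ is, provided the *same* set serves for all $n\in[N,2N)$. This follows from Lemma 2. Such a set exists because weak shear, once it occurs, persists for many consecutive $n$ (Lemma 4). We use nothing about this set except its measure. No towers, bootstrap, Denjoy–Koksma inequality or correlation decay estimates are needed.

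Several ingredients are borrowed.

- The use of convexity of $\varphi_n$ to produce shear goes back to [Ko].
- Integration by parts for weighted rotation operators is classical in the spectral theory of skew products; see [ILR].
- Coboundaries and thinly supported test functions are used in [FU] and [FFK]. Bounding the multiplicity below by the rank of a matrix of spectral densities is taken from [FFK].
- Lemma 2 combines two standard devices: the large sieve inequality for separated frequencies, and completion of sums.
- Lemma 4 is a quantitative transience statement. Berk and Kotlewski [BK] prove related dissipativity results for non-integrable cocycles.

No result from these papers is used. Beyond basic analysis, we need only Dirichlet's approximation theorem, ergodicity of irrational rotations, and the spectral theorem.

### Conventions

We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on $\alpha$, $\varphi$, the profile $\psi$ introduced below, and $\varepsilon$ when it is present. The Lebesgue measure of $E\subset\mathbb T$ is $|E|$. We ignore the countable orbit of $0$, on which some Birkhoff sums are undefined.

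By (S) and integration, there are $c,C>0$ such that, on all of $\mathbb T\setminus\{0\}$,
$$|\varphi^{(k)}(x)|\le C\|x\|^{-k-\gamma}\quad(k=0,1,2),\qquad\varphi''(x)\ge c\|x\|^{-2-\gamma}-C.\tag{1}$$
Also $\varphi(x)\to+\infty$ as $x\to0$, so $h:=\min\varphi>0$. Hence
$$|\varphi_k-\varphi_l|\ge h|k-l|\qquad(k,l\in\mathbb Z).\tag{2}$$

## 2. Correlations as a series

A *profile* is a nonzero real function $\psi\in C_c^\infty(0,h)$ with $\int\psi=0$. For $u\in C^1(\mathbb T)$, define $u\otimes\psi\in L^2_0(M)$ by $(u\otimes\psi)(x,s)=u(x)\psi(s)$.

**Lemma 1.** *As $t$, $u$ and $\psi$ vary, the functions $U_t(u\otimes\psi)$ span a dense subspace of $L^2_0(M)$.*

*Proof.* Let $g\in L^2(M)$ be orthogonal to all of them. The function $G(x,s)=g(T^s(x,0))$ is locally square integrable on $\mathbb T\times\mathbb R$, and
$$\iint G(x,s+t)\,\overline{u(x)}\,\psi(s)\,dx\,ds=0.$$
Take $\psi=\zeta'$ with $\zeta\in C_c^\infty(0,h)$. Since $t$ is arbitrary, a partition of unity shows that $\partial_sG=0$ as a distribution. So $G(x,s)=G_0(x)$ almost everywhere. The identity $G(x,s+\varphi(x))=G(x+\alpha,s)$ shows that $G_0$ is invariant under the rotation. Thus $g$ is constant. ∎

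Fix a profile $\psi$, put $\hat\psi(\tau)=\int\psi(s)e^{-is\tau}ds$, and define two finite measures on $\mathbb R$:
$$d\nu=\frac1{2\pi}|\hat\psi(\tau)|^2\,d\tau,\qquad d\omega=\frac{d\tau}{\pi(1+\tau^2)}.$$
Their Fourier transforms are
$$\int e^{it\tau}d\nu=\int\psi(s+t)\psi(s)\,ds,\qquad\int e^{it\tau}d\omega=e^{-|t|}.$$
Since $\hat\psi$ is entire and not identically zero, $\nu$ is equivalent to Lebesgue measure. Since $\hat\psi$ is a Schwartz function vanishing at $0$,
$$(1+|\tau|^{-1})\,d\nu\lesssim d\omega.\tag{3}$$

For $\tau\in\mathbb R$, let $V_\tau$ be the unitary operator on $L^2(\mathbb T)$ whose powers are
$$V_\tau^nu(x)=e^{-i\tau\varphi_n(x)}u(x+n\alpha).$$
By the definition of the flow,
$$U_t(u\otimes\psi)(x,s)=\sum_{n\in\mathbb Z}u(x+n\alpha)\,\psi(s+t-\varphi_n(x)).$$
Multiplying by $\overline{v(x)}\psi(s)$ and integrating gives
$$\langle U_t(u\otimes\psi),v\otimes\psi\rangle=\sum_{n\in\mathbb Z}\int e^{it\tau}\langle V_\tau^nu,v\rangle\,d\nu(\tau).\tag{4}$$
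For each $t$, only finitely many terms are nonzero, by (2).

Our aim is to sum the series $\sum_n\langle V^n_\tau u,v\rangle$ in $L^1(\nu)$.

## 3. A summation lemma

For $N\ge2$ and a sequence $(b_n)_{N\le n<2N}$, put
$$\operatorname{Var}(b_n)=\max_n|b_n|+\sum_{N\le n<2N-1}|b_{n+1}-b_n|.$$
This is a norm, and $\operatorname{Var}(a_nb_n)\le\operatorname{Var}(a_n)\operatorname{Var}(b_n)$. For a sequence of functions on $\mathbb T$ we take $\operatorname{Var}$ pointwise, obtaining a function on $\mathbb T$.

**Lemma 2.** *For $u,v_N,\dots,v_{2N-1}\in L^2(\mathbb T)$,*
$$\int\Big|\sum_{N\le n<2N}\langle V_\tau^nu,v_n\rangle\Big|\,d\omega(\tau)\lesssim(\log N)\,\|u\|_2\,\|\operatorname{Var}(v_n)\|_2 .$$

*Proof.* First, for $f\in L^2(\mathbb T)$ and finitely many scalars $z_k$,
$$\int\Big\|\sum_kz_kV_\tau^kf\Big\|_2^2\,d\omega(\tau)\lesssim\|f\|_2^2\sum_k|z_k|^2.\tag{5}$$
Indeed, with $a_k(x)=z_kf(x+k\alpha)$, the left side equals $\int_{\mathbb T}\sum_{k,l}a_k\overline{a_l}\,e^{-|\varphi_k-\varphi_l|}\,dx$. Now use (2) and $2|a_ka_l|\le|a_k|^2+|a_l|^2$.

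Set $v_n=0$ for $n\notin[N,2N)$. Write $e(\theta)=e^{2\pi i\theta}$ and $w_\theta=\sum_ne(-n\theta)v_n$, so that $v_n=\int_0^1e(n\theta)w_\theta\,d\theta$. Summation by parts gives $|w_\theta|\le\min(N,\|\theta\|^{-1})\operatorname{Var}(v_n)$ pointwise. Therefore
$$\int_0^1\|w_\theta\|_2\,d\theta\lesssim(\log N)\,\|\operatorname{Var}(v_n)\|_2.\tag{6}$$
Since $V_\tau$ is unitary,
$$\begin{aligned}\sum_n\langle V_\tau^nu,v_n\rangle&=\frac1N\sum_{l=0}^{N-1}\ \sum_{k=N}^{3N-1}\langle V_\tau^ku,V_\tau^lv_{k-l}\rangle\\&=\frac1N\int_0^1\Big\langle\sum_{k=N}^{3N-1}e(-k\theta)V_\tau^ku,\ \sum_{l=0}^{N-1}e(-l\theta)V_\tau^lw_\theta\Big\rangle\,d\theta .\end{aligned}$$
By Cauchy–Schwarz and (5), the last inner product has $L^1(\omega)$ norm $\lesssim N\|u\|_2\|w_\theta\|_2$. Integrate in $\theta$ and apply (6). ∎

## 4. Strong shear throughout a dyadic block

**Lemma 3.** *Let $\varepsilon>0$.*

*(a) Let $x\in\mathbb T$ and $n\ge1$, and let $j_0$ minimise $\|x+j\alpha\|$ over $0\le j<n$. Then*
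$$\sum_{0\le j<n,\ j\ne j_0}|\varphi^{(k)}(x+j\alpha)|\lesssim n^{k+\gamma+\varepsilon}\qquad(k=1,2).$$

*(b) For all sufficiently large $n$ and all $Y>0$,*
$$|\{x:|\varphi_n'(x)|\le Y\}|\lesssim Y\,n^{-1-\gamma+\varepsilon}.$$

*Proof.* It suffices to take $\varepsilon$ small and to prove both bounds with $3\varepsilon$ in place of $\varepsilon$.

(a) By (D), the $n$ points $x+j\alpha$ are $\sigma$-separated, where $\sigma=c_\varepsilon n^{-1-\varepsilon}$. List them as $y_0,y_1,\dots$ in order of increasing distance from $0$. Then $\|y_i\|\ge i\sigma/2$. By (1), the sum is $\lesssim\sum_{i\ge1}(i\sigma)^{-k-\gamma}\lesssim\sigma^{-k-\gamma}$.

(b) By Dirichlet's theorem, there are coprime $p,q$ with $1\le q\le n$ and $|q\alpha-p|\le1/n$. By (D), $q\gtrsim n^{1-\varepsilon}$. For $0\le j<q$, the point $x+j\alpha$ is within $1/q$ of $x+jp/q$. So one of these points is within $2/q$ of $0$, and (1) gives, for large $n$,
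$$\varphi_n''(x)\ge c\,(q/2)^{2+\gamma}-Cn\gtrsim n^{2+\gamma-3\varepsilon}.$$
The singularities of $\varphi_n$ cut $\mathbb T$ into $n$ arcs. On each arc, $\{|\varphi_n'|\le Y\}$ is therefore an interval of length $\lesssim Yn^{-2-\gamma+3\varepsilon}$. ∎

From now on $\delta=\gamma/16$. For $N\ge2$, put
$$R=N^{1+\gamma-2\delta},\qquad m(x)=\min_{N\le n<2N}|\varphi_n'(x)|.$$

**Lemma 4.** $\ |\{m\le2R\}|\lesssim N^{-\gamma\delta/2}$.

*Proof.* We may assume that $N$ is large. Let $\varepsilon=\gamma\delta/4$ and $L=\lceil N^{1-\delta}\rceil$, so that $R\le L^{1+\gamma}$. The grid $\Lambda=(N+L\mathbb Z)\cap[N,3N]$ has at most $3N/L$ points.

Suppose that $|\varphi_n'(x)|\le2R$ for some $n\in[N,2N)$. Choose $a,a+L\in\Lambda$ with $a\le n<a+L$. Then
$$\varphi_n'(x)-\varphi_a'(x)=\sum_{a\le j<n}\varphi'(x+j\alpha),\qquad\varphi_{a+L}'(x)-\varphi_n'(x)=\sum_{n\le j<a+L}\varphi'(x+j\alpha).$$
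Among the $L$ points occurring here, pick one closest to $0$. It occurs in only one of the two sums. By Lemma 3(a), the other sum is $O(L^{1+\gamma+\varepsilon})$. Hence $|\varphi_b'(x)|\lesssim L^{1+\gamma+\varepsilon}$ for $b=a$ or for $b=a+L$.

Apply Lemma 3(b) to each $b\in\Lambda$ and add:
$$|\{m\le2R\}|\lesssim\frac NL\,L^{1+\gamma+\varepsilon}N^{-1-\gamma+\varepsilon}\le\Big(\frac LN\Big)^{\gamma}N^{2\varepsilon}\lesssim N^{-\gamma\delta/2}.\qquad∎$$

## 5. The block estimate

For $u\in C^1(\mathbb T)$, put $\|u\|_{(N)}=\|u\|_2+N^{-1-\delta}\|u'\|_2$.

**Proposition 5.** *For each $N\ge2$ there is a set $B_N\subset\mathbb T$, with $|B_N|\lesssim N^{-\gamma\delta/2}$, such that for all $u,v\in C^1(\mathbb T)$*
$$\int\Big|\sum_{N\le n<2N}\langle V_\tau^nu,v\rangle\Big|\,d\nu(\tau)\lesssim(\log N)\Big(\|u\|_2\,\|1_{B_N}v\|_2+N^{-\delta}\|u\|_{(N)}\|v\|_{(N)}\Big).$$

*Proof.* **The cutoff.** Put
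$$r=N^{-1-\delta},\qquad\Delta(x)=\min_{0\le j<2N}\|x+j\alpha\|,\qquad B_N=\{\Delta\le2r\}\cup\{m\le2R\}.$$
Since $|\{\Delta\le2r\}|\le8N^{-\delta}$, Lemma 4 gives the bound on $|B_N|$.

The set $E=\{\Delta\ge r\}$ is a finite union of closed arcs, on which $\varphi_n$ is $C^2$ for $N\le n<2N$. On $E$, use (1) for the point closest to $0$ and Lemma 3(a) for the others. This gives
$$\sum_{0\le j<2N}|\varphi'(x+j\alpha)|\lesssim N^{1+\gamma+2\delta},\qquad\sum_{0\le j<2N}|\varphi''(x+j\alpha)|\lesssim N^{2+\gamma+3\delta}.\tag{7}$$

Let $\kappa(s)=\min(1,\max(0,s-1))$. Define $\chi=\kappa(\Delta/r)\,\kappa(m/R)$ on $E$, and $\chi=0$ elsewhere. Then $0\le1-\chi\le1_{B_N}$. On each arc of $E$, the function $\Delta$ has Lipschitz constant at most $1$, and $m$ has Lipschitz constant $\lesssim N^{2+\gamma+3\delta}$, by (7). Also $\chi$ vanishes at the endpoints of the arc. So $\chi$ is Lipschitz, and almost everywhere
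$$|\chi'|\lesssim r^{-1}+R^{-1}N^{2+\gamma+3\delta}\lesssim N^{1+5\delta}.$$

**Integration by parts.** For $N\le n<2N$, put $b_n=\chi/\varphi_n'$ where $\chi>0$, and $b_n=0$ elsewhere. Since $|\varphi_n'|\ge R$ where $\chi>0$, we have $b_n=\chi\varphi_n'/\max(|\varphi_n'|,R)^2$ on $E$. Thus $b_n$ is Lipschitz and vanishes at the endpoints of the arcs of $E$.

Write $v=(1-\chi)v+\varphi_n'b_nv$ and integrate the second term by parts on these arcs. For $\tau\ne0$ we get
$$\langle V_\tau^nu,v\rangle=\langle V_\tau^nu,(1-\chi)v\rangle+\frac1{i\tau}\langle V_\tau^n(u'),b_nv\rangle+\frac1{i\tau}\langle V_\tau^nu,\,b_nv'+b_n'v\rangle.\tag{8}$$

**Variation in $n$.** Recall that $\varphi_{n+1}(x)-\varphi_n(x)=\varphi(x+n\alpha)$ and $\gamma=16\delta$. Where $\chi>0$, (7) gives
$$\operatorname{Var}(1/\varphi_n')\lesssim R^{-1}+R^{-2}N^{1+\gamma+2\delta}\lesssim N^{-1-10\delta},\qquad\operatorname{Var}(\varphi_n'')\lesssim N^{2+19\delta}.$$
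On this set $b_n'=\chi'/\varphi_n'-\chi\varphi_n''/(\varphi_n')^2$ almost everywhere. On $\{\chi=0\}$, both $b_n$ and $b_n'$ vanish almost everywhere. Hence, almost everywhere on $\mathbb T$,
$$\operatorname{Var}(b_n)\lesssim N^{-1-10\delta},\qquad\operatorname{Var}(b_n')\lesssim N^{1+5\delta}N^{-1-10\delta}+N^{2+19\delta}N^{-2-20\delta}\lesssim N^{-\delta}.$$

Now sum (8) over $n$, use (3), and apply Lemma 2 to each of the three terms. The integral in the proposition is at most a constant times
$$(\log N)\Big(\|u\|_2\|1_{B_N}v\|_2+N^{-1-10\delta}\big(\|u'\|_2\|v\|_2+\|u\|_2\|v'\|_2\big)+N^{-\delta}\|u\|_2\|v\|_2\Big).$$
This implies the stated bound. ∎

Since $\langle V_\tau^{-n}u,v\rangle=\overline{\langle V_\tau^nv,u\rangle}$, the same bound, with $u$ and $v$ exchanged, holds for the block $-2N<n\le-N$.

## 6. Proof of Theorem A

### Absolute continuity

Fix $u,v\in C^1(\mathbb T)$. Since $\|1_{B_N}v\|_2\le\|v\|_\infty|B_N|^{1/2}$, and likewise for $u$, the block bounds are summable over $N=2,4,8,\dots$. Hence the limit
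$$D_{u,v}(\tau)=\lim_{k\to\infty}\sum_{|n|<2^k}\langle V_\tau^nu,v\rangle$$
exists in $L^1(\nu)$. By (4),
$$\langle U_t(u\otimes\psi),v\otimes\psi\rangle=\int e^{it\tau}D_{u,v}(\tau)\,d\nu(\tau)\qquad(t\in\mathbb R).\tag{9}$$
So the spectral measure of $u\otimes\psi$ is $D_{u,u}\,d\nu$, which is absolutely continuous. This holds for every $u$ and every profile $\psi$. The vectors with absolutely continuous spectral measure form a closed invariant subspace. By Lemma 1, it contains $L^2_0(M)$.

### Lebesgue type and infinite multiplicity

Fix one profile $\psi$. The spectrum is absolutely continuous and $\nu$ is equivalent to Lebesgue measure. So the spectral theorem provides Borel sets $A_1\supset A_2\supset\cdots$ in $\mathbb R$ and a unitary identification
$$L^2_0(M)\cong\bigoplus_{j\ge1}L^2(A_j,\nu),$$
under which $U_t$ is multiplication by $e^{it\tau}$. We must show that $\nu(\mathbb R\setminus A_p)=0$ for every $p$.

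Given $u_1,\dots,u_p\in C^1(\mathbb T)$, let $(f_{a,j})_{j\ge1}$ represent $u_a\otimes\psi$, with $f_{a,j}=0$ off $A_j$. By (9) and uniqueness of Fourier transforms,
$$D_{u_a,u_b}=\sum_jf_{a,j}\overline{f_{b,j}}\qquad\text{almost everywhere.}$$
Off $A_p$, only the terms $j<p$ survive, so the $p\times p$ matrix $(D_{u_a,u_b})$ is singular there. A singular matrix differs from the identity matrix $I$ by at least $1$ in operator norm, and hence in the sum of the absolute values of the entries. Therefore
$$\nu(\mathbb R\setminus A_p)\le\sum_{a,b=1}^p\|D_{u_a,u_b}-I_{ab}\|_{L^1(\nu)}.\tag{10}$$

Fix orthonormal functions $g_1,\dots,g_p\in C_c^\infty(0,1)$. Let $K$ be a large power of $2$ and put $\ell=K^{-1-\delta}$. For $y\in\mathbb T$, let
$$u_a^y(x)=\ell^{-1/2}g_a\big((x-y)/\ell\big)$$
on the arc $[y,y+\ell]$, and $u_a^y=0$ elsewhere. These functions are orthonormal. By (D), if $K$ is large then $\|n\alpha\|>\ell$ for $0<|n|<K$. For such $n$, the functions $V_\tau^nu_a^y$ and $u_b^y$ have disjoint supports. Thus
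$$\sum_{|n|<K}\langle V_\tau^nu_a^y,u_b^y\rangle=I_{ab}\qquad\text{for all }\tau.$$

For $N\ge K$ we have $\|u_a^y\|_{(N)}\le1+\|g_a'\|_2$. So (10) and Proposition 5 give
$$\nu(\mathbb R\setminus A_p)\le C\sum_{N=2^k\ge K}(\log N)\Big(N^{-\delta}+\sum_{a=1}^p\|1_{B_N}u_a^y\|_2\Big),$$
with $C$ independent of $K$ and $y$.

Finally, average over $y$. By Fubini's theorem, $\int_{\mathbb T}\|1_{B_N}u_a^y\|_2^2\,dy=|B_N|$. So Cauchy–Schwarz yields
$$\nu(\mathbb R\setminus A_p)\le C\sum_{N=2^k\ge K}(\log N)\big(N^{-\delta}+p\,|B_N|^{1/2}\big).$$
The right side is the tail of a convergent series. Letting $K\to\infty$ gives $\nu(\mathbb R\setminus A_p)=0$. This proves Theorem A. ∎

## 7. Proof of Corollary B

We show that the flow is isomorphic to a special flow satisfying (S) with $\gamma=1/3$.

**The special flow.** On $\mathbb R^2$, put
$$P(x)=x-\frac{\sin2\pi x}{2\pi},\qquad H(x,y)=(1-\alpha)P(y)-\alpha P(x).$$
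The equations are $\dot x=H_y$ and $\dot y=-H_x$. So the flow preserves area and $H$. Its fixed points are the points of $\mathbb Z^2$. Off $\mathbb Z^2$ we have $\frac d{dt}(x+y)=H_y-H_x>0$. In particular, $H$ is strictly monotone on each line $x+y=\text{const}$. Moreover,
$$H(x-1,y+1)=H(x,y)+1,\qquad H(x-1,y)=H(x,y)+\alpha.$$

The line $x+y=-\frac12$ thus projects to a closed transversal in $\mathbb T^2$, smoothly parametrised by $\theta=H\bmod1$. The fixed points in the strip $|x+y|\le\frac12$ are $(-k,k)$, $k\in\mathbb Z$, and $H(-k,k)=k$. So for $\theta\notin\mathbb Z$, the orbit $H=\theta$ crosses the strip in a finite time $\varphi(\theta)>0$, which is smooth and $1$-periodic in $\theta$.

Translating the exit point by $(-1,0)$ shows that the return map is $\theta\mapsto\theta+\alpha$. In the coordinates $(\theta,t)$, area is $d\theta\,dt$. Up to a null set, the flow is therefore the special flow over this rotation under $\varphi$.

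**The singularity.** Near $0$, the function $P(x)$ is $x^3$ times a positive analytic function. So the equations
$$(s+z)^3=(1-\alpha)P(y),\qquad(s-z)^3=\alpha P(x)$$
define analytic coordinates $(s,z)$ near the origin. In these coordinates $H=6s^2z+2z^3$. Area is $a(s,z)\,ds\,dz$, with $a$ smooth and positive, and $\dot s=H_z/a$.

Let $Z(s,\theta)$ be the unique real solution of $6s^2Z+2Z^3=\theta$, so that $Z_\theta=1/H_z$. For a small fixed $s_0>0$ and $\theta\neq0$ near $0$,
$$\varphi(\theta)=\int_{-s_0}^{s_0}a(s,Z)\,Z_\theta\,ds+(\text{a function smooth at }\theta=0).$$
The function $Z$ is smooth off the origin and odd in $\theta$, and $Z(\lambda s,\lambda^3\theta)=\lambda Z(s,\theta)$ for $\lambda>0$. With $\rho=|s|+|\theta|^{1/3}$, it follows that
$$|\partial_\theta^kZ|\lesssim\rho^{1-3k}\quad(0\le k\le3),\qquad\int_{\mathbb R}Z_\theta\,ds=c\,|\theta|^{-1/3}\quad\text{with }c>0.$$
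Consequently,
$$\partial_\theta^2\big(a(s,Z)Z_\theta\big)=aZ_{\theta\theta\theta}+3a_zZ_\theta Z_{\theta\theta}+a_{zz}Z_\theta^3=a(0,0)Z_{\theta\theta\theta}+O(\rho^{-7}).$$
Now $\int_{\mathbb R}\rho^{-7}ds=O(\theta^{-2})$ and $\int_{|s|>s_0}|Z_{\theta\theta\theta}|\,ds=O(1)$. Hence
$$\varphi''(\theta)=\tfrac49\,c\,a(0,0)\,|\theta|^{-7/3}+O(\theta^{-2}).$$
This gives (S) with $\gamma=1/3$, and Theorem A applies. ∎
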